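\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{problem}{Problem}[section]
\newtheorem*{quotedtheorem}{Theorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}

\title{Strong Complete Mappings of Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A strong complete mapping of a group $G$ is a bijection $\alpha\colon G\to G$ for which $x\mapsto x\alpha(x)$ and $x\mapsto x^{-1}\alpha(x)$ are bijections too. For cyclic groups these are the solutions of the toroidal queens problem. Evans asked which finite groups have such a mapping, and we answer his question for all sufficiently large groups. A large group has a strong complete mapping unless it has a non-trivial cyclic Sylow $2$-subgroup, or a non-trivial cyclic Sylow $3$-subgroup with a normal complement. In particular, all but finitely many non-abelian finite simple groups have one. The proof combines a transfer argument, a uniform spectral gap for the reflections $g\mapsto bg^{-1}b$, and absorption. It does not use the classification of finite simple groups. We end with consequences for semigroups and some open problems.
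\end{abstract}

\section{Introduction}

A bijection $\alpha$ of a semigroup is a \emph{complete mapping} if $x\mapsto x\alpha(x)$ is bijective, and the maps which arise in the second role are the \emph{orthomorphisms}. A map which plays both roles is a \emph{strong complete mapping}. For a group, this says that
\[
x\mapsto x^{-1}\alpha(x),\qquad x\mapsto\alpha(x),\qquad x\mapsto x\alpha(x)
\]
are all bijections. Maps are written on the left throughout.

Let $p\in\{2,3\}$. We say that a finite group is \emph{obstructed at $p$} if it has a non-trivial cyclic Sylow $p$-subgroup with a normal complement. For $p=2$ the complement exists automatically, by Burnside's transfer theorem. A group obstructed at neither prime is \emph{unobstructed}. We prove the following results.
\begin{enumerate}\itemsep0pt
\item A sufficiently large finite group has a strong complete mapping if and only if it is unobstructed (Theorem~\ref{t:main}).
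\item For a finite group of any order, the linear equations which describe a strong complete mapping have a solution in integers if and only if the group is unobstructed (Theorem~\ref{t:lattice}).
\item A finite inverse semigroup whose non-trivial maximal subgroups are sufficiently large has a strong complete mapping if and only if it is a union of unobstructed groups (Corollary~\ref{c:semigroups}).
\end{enumerate}
The threshold on the order is very large, and we do not estimate it. Some threshold is needed, since the two non-abelian groups of order $8$ have no strong complete mapping; see \cite{Evans13}.

For ordinary complete mappings, only the prime $2$ matters. This was conjectured by Hall and Paige \cite{HP} and proved by Wilcox, Evans and Bray \cite{Wilcox,Evans09,BCCSZ}. Eberhard, Manners and Mrazovi\'c \cite{EMM} and M\"uyesser and Pokrovskiy \cite{MP} later found proofs for large groups that avoid the classification of finite simple groups.

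The strong version goes back to P\'olya \cite{Polya}, who showed that $n$ non-attacking queens fit on the $n\times n$ torus exactly when $n$ is prime to $6$. Bowtell and Keevash \cite{BK} estimated the number of solutions. Evans proved that a group obstructed at $3$ has no strong complete mapping \cite{Evans90}, settled the abelian case \cite{Evans12}, and posed the general problem; see his survey \cite{Evans13}. Beyond groups of order prime to $6$, where $\alpha(x)=x^2$ works, existence has been proved for particular families. These include most $3$-groups \cite{AG,Grz} and many $2$-groups \cite{ACG}. M\"uyesser and Pokrovskiy \cite{MP} repeated Evans's problem and suggested combining their methods with those of \cite{BK}. Ara\'ujo, Bentz, Cameron, Hendrey and Kinyon \cite{ABCHK} recently took the notion to semigroups, and proved that a finite semigroup with a strong complete mapping is a union of groups.

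We look for a perfect matching in a $4$-uniform hypergraph. Two difficulties arise that have no counterpart in the Hall--Paige problem. First, the divisibility conditions are governed by a functional equation of parallelogram type, whose solutions need not factor through the abelianization; compare March\'e and Wolff \cite{MW}. We control them with the group generated by the reflections $g\mapsto bg^{-1}b$. Second, the pair $(x^{-1}y,xy)$ determines only $x^2$. In a group with many involutions the codegrees are therefore comparable to the degrees, and the usual theorems on almost perfect matchings do not apply directly.

Section~\ref{s:lattice} determines the divisibility conditions, and Section~\ref{s:words} shows that short integer relations have short derivations. Section~\ref{s:few} constructs strong complete mappings of groups with few squares. For the other groups, Sections~\ref{s:gadget} and~\ref{s:absorber} build an absorber, and Section~\ref{s:cover} covers almost everything outside it. The classification is completed in Section~\ref{s:main}, and Section~\ref{s:problems} lists some problems.

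The overall scheme of absorption follows \cite{MP}, and the lattice of the cyclic case was studied in \cite{BK}. We also adapt Keevash's splitting and elimination of signed edges \cite{Keevash}, the regularity boosting of Glock, K\"uhn, Lo and Osthus \cite{GKLO}, and Kahn and Kayll's use of hard-core distributions for large codegrees \cite{KK}. Apart from textbook results, we rely on a bound of Neumann and Vaughan-Lee \cite{NVL} and a matching theorem of Ehard, Glock and Joos \cite{EGJ}. Both are stated where they are used.

\section{The two obstructions}\label{s:lattice}

Throughout, $G$ is a group of order $n$. Let $X,A,B,C$ be disjoint copies of $G$, with union $V$. We often identify a vertex with the group element that it copies. For $x,b\in G$ put
\[
e(x,b)=\{x_X,\ (x^{-1}b)_A,\ b_B,\ (xb)_C\}.
\]
We call $x$ the \emph{label} and $b$ the \emph{letter} of this edge. Let $E$ be the set of these edges and $\cH=(V,E)$. A map $\alpha$ is a strong complete mapping exactly when the edges $e(x,\alpha(x))$ form a perfect matching. Every vertex has degree $n$. Two vertices in different parts lie on exactly one edge, unless the parts are $A$ and $C$.

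A \emph{chain} is an element of $\Z^E$. The \emph{boundary} $\partial\colon\R^E\to\R^V$ sends an edge to the sum of its vertices, and we put $L=\partial\Z^E$. If a set $S\subseteq V$ has a perfect matching, then its indicator $\one_S$ lies in $L$. The sum of all edges has boundary $n\one_V$, so the order $d(G)$ of $\one_V$ in $\Z^V/L$ divides $n$.

\begin{theorem}\label{t:lattice}
The number $d(G)$ is the product of the primes at which $G$ is obstructed.
\end{theorem}

\begin{proof}
A homomorphism $f$ from $\Z^V$ to an abelian group vanishes on $L$ exactly when its restrictions to the four parts satisfy
\begin{equation}\label{e:fe}
f_X(x)+f_A(x^{-1}y)+f_B(y)+f_C(xy)=0\qquad(x,y\in G).
\end{equation}

Suppose that $G$ is obstructed at $p$. Then $G$ maps onto $\Z/m\Z$, where $m>1$ is a power of $p$, with kernel of order prime to $p$. Pull back the solution $(t,0,t,-t)$ of \eqref{e:fe} if $p=2$, and $(-2t^2,t^2,-2t^2,t^2)$ if $p=3$. Then $f(\one_V)$ is a unit multiple of $m(m-1)/2$ or of $m(m-1)(2m-1)/6$, respectively. This is non-zero modulo $m$, so $p$ divides $d(G)$.

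Now let $p$ be any prime, and let $f$ be a solution with values in the divisible group $\Z[1/p]/\Z$. It suffices to show that $pf(\one_V)=0$, and that $f(\one_V)=0$ unless $G$ is obstructed at $p$. Subtracting four constants with sum zero, we may assume that all four functions vanish at $1$. Taking $x=1$ gives $f_A+f_B+f_C=0$. Hence the sum of $f$ over the four copies of a subgroup $H$ is
\[
\Sigma(H)=\sum_{x\in H}f_X(x).
\]
Summing \eqref{e:fe} over $y\in\langle x\rangle$ shows that $f_X(x)$ is killed by the order of $x$. Summing it over $x\in H$ gives
\[
\sum_{g\in Hy}f_B(g)=\Sigma(H)+|H|f_B(y).
\]
Taking $y\in H$, we see that $f_B$ has sum $\Sigma(H)$ on $H$, and that $f_B(y)$ is killed by the $p$-part of the order of $y$. Summing over the cosets of $H$ in a subgroup $J\ge H$, we obtain
\begin{equation}\label{e:transfer}
\Sigma(J)=|J:H|\,\Sigma(H),
\end{equation}
provided that the order of every $p$-element of $J$ divides $|H|$. In particular, $f(\one_V)=|G:P|\,\Sigma(P)$ for a Sylow $p$-subgroup $P$.

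If $p\ge5$, the edges $e(x,x^2)$ with $x\in P$ cover the four copies of $P$ once, so $\Sigma(P)=0$. Let $p\le3$. If $H=\langle g\rangle$ is a $p$-group, then the edges $e(x,x^2g^i)$, with $x\in H$ and $0\le i<p$, cover the four copies of $H$ exactly $p$ times. Thus $p\Sigma(H)=0$. If $J$ is a non-cyclic $p$-group and $H$ is maximal in $J$, then \eqref{e:transfer} gives $\Sigma(J)=p\Sigma(H)$, which is zero by induction.

There remains the case where $p=3$ and $P$ is cyclic without a normal complement. By Burnside's theorem, some $2$-element $t$ inverts $P$. Put $J=P\langle t\rangle$ and $J_0=P\langle t^2\rangle$. The elements of $J\setminus J_0$ are $2$-elements, so $f_X$ vanishes on them. By \eqref{e:transfer},
\[
0=\Sigma(J)-\Sigma(J_0)=|J_0:P|\,\Sigma(P),
\]
and hence $\Sigma(P)=0$.
\end{proof}

\section{Words and short relations}\label{s:words}

In this section we show that every short vector of $L$ is the boundary of a short chain. Put $\ell=2\lceil\log_2n\rceil+2$. We write $u\lesssim v$ if $u\le\ell^{c}v$ for an absolute constant $c$.

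Let $K$ be the subgroup generated by the squares of $G$. Keeping only the vertices in $A\cup C$ turns $\cH$ into a bipartite multigraph $\cG$, whose components correspond to the cosets of $K$. The edge at $g$ with letter $b$ leads to
\[
s_b(g)=bg^{-1}b.
\]
We regard a walk in $\cG$ as a chain, counting a step from $A$ to $C$ positively and a step from $C$ to $A$ negatively. The group $G$ acts on $\cH$ by $e(x,b)g=e(x,bg)$. This action fixes $X$ pointwise and makes $\partial$ a map of right $\Z G$-modules.

A \emph{word} is a sequence $W=(b_1,\dots,b_k)$ of elements of $G$. Its \emph{value} is the permutation $s_{b_k}\cdots s_{b_1}$. It is \emph{null} if $k$ is even and its value is the identity. For $a\in A$, let $W[a]$ be the walk from $a$ with these letters. The part of its boundary in $B$ is
\[
\zeta(W)=b_1-b_2+b_3-\cdots\in\Z G.
\]
If $W$ is null, then $W[a]$ is closed for every $a$. We write $\overline W$ for the reversed word and $Wg$ for $(b_1g,\dots,b_kg)$.

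The values of the words of even length form a group $\Gamma$, generated by the maps $t_b=s_bs_1$. Let $(u,v)\in G\times G$ act on $G$ by $g\mapsto ugv^{-1}$. Then $t_b$ is induced by $(b,b^{-1})$, so $|\Gamma|\le n^2$.

\begin{lemma}\label{l:gap}
In any unitary representation of $\Gamma$, the average of the $t_b$ has norm at most $1/2$ on the orthogonal complement of the fixed vectors. Every element of $\Gamma$ is the value of a word of length $\ell$.
\end{lemma}

\begin{proof}
The average is self-adjoint, and its $1$-eigenspace consists of the fixed vectors. Every irreducible representation of $\Gamma$ occurs in the restriction of an irreducible representation $\rho_1\otimes\rho_2$ of $G\times G$. By Schur orthogonality, the average of $\rho_1(b)\otimes\rho_2(b^{-1})$ is zero if $\rho_1\not\cong\rho_2$. If $\rho_1=\rho_2$, it is the interchange of the tensor factors divided by $\dim\rho_1$. So every eigenvalue other than $1$ has modulus at most $1/2$.

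Consequently, multiplication by a uniformly random $s_b$ at least halves the Euclidean norm of a function with sum zero on $\Gamma$ or on $s_1\Gamma$. As $2^{-\ell}\le1/(2|\Gamma|)$, the last assertion follows.
\end{proof}

\begin{lemma}\label{l:diff}
Let $W$ be a word of even length $k$, and let $g,h\in G$. There is a null word $W'$ of length $4k+4$ such that, for all $a\in A$ and $g'\in G$, the boundary of $W'[a](1-g')$ is supported on $B$ and equals $\zeta(W)(1-g)(1-h)(1-g')$.
\end{lemma}

\begin{proof}
Right multiplication by $g$ conjugates $s_b$ to $s_{bg}$. So if the value of $W$ is induced by $(u,v)$, then that of $Wg$ is induced by $(u,g^{-1}vg)$. The concatenation $D=W\,\overline{Wg}$ thus has a value induced by some $(1,y)$, and $\zeta(D)=\zeta(W)(1-g)$. The value of $Dh$ is induced by $(1,h^{-1}yh)$, and so it is the conjugate of the value of $D$ by $t_h$. Hence the concatenation
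\[
W'=(h,1)\,D\,(1,h)\,\overline{Dh},
\]
in which $(h,1)$ and $(1,h)$ are words of length two, is null. It has $\zeta(W')=\zeta(W)(1-g)(1-h)$. The boundary of $W'[a]$ lies in $X\cup B$, and $1-g'$ kills the part in $X$.
\end{proof}

Call $z\in\R^V$ \emph{balanced} if it has the same sum on all four parts, and the same sum on the two sides of each component of $\cG$. Every boundary is balanced.

\begin{lemma}\label{l:real}
Every balanced $z$ is the boundary of some $\lambda\in\R^E$ with $\|\lambda\|_1\lesssim\|z\|_1$ and $\|\lambda\|_\infty\lesssim\|z\|_\infty/n$.
\end{lemma}

\begin{proof}
Let $s$ be the sum of $z$ on each part, and put
\[
\lambda_1(e(x,b))=\frac{z(x_X)+z(b_B)}n-\frac s{n^2}.
\]
Then $z'=z-\partial\lambda_1$ vanishes on $X\cup B$ and equals $z-s/n$ on $A\cup C$. Let $f$ equal $z'$ on $A$ and $-z'$ on $C$. It has sum zero on every component of $\cG$.

Let $P$ be the transition matrix of the lazy random walk on $\cG$. The orbits of $\Gamma$ on $G$ are the cosets of $K$, so Lemma~\ref{l:gap} gives $\|P^kf\|_2\le(3/4)^k\|f\|_2$. Also $P$ increases neither $\|\cdot\|_1$ nor $\|\cdot\|_\infty$. Therefore $u=\sum_{k\ge0}P^kf$ satisfies $\|u\|\lesssim\|f\|$ in both of these norms.

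For an edge $e$ with ends $a\in A$ and $c\in C$, put $\lambda_2(e)=(u(a)-u(c))/(2n)$. Since $u-Pu=f$, we have $\partial\lambda_2=z'$ on $A\cup C$. The edges through a vertex of $X\cup B$ cover $A\cup C$ once, so $\partial\lambda_2$ is constant on $X\cup B$. By balance the constant is zero. Take $\lambda=\lambda_1+\lambda_2$.
\end{proof}

\begin{lemma}\label{l:kernel}
The kernel of $\partial$ in $\R^E$ is spanned by chains $\tau$ with $\|\tau\|_1\le12\ell$.
\end{lemma}

\begin{proof}
Let $\omega$ be a linear functional on $\R^E$ that kills all such chains in the kernel. We must show that $\omega$ factors through $\partial$. After subtracting a function of the label and a function of the letter, we may assume that $\omega$ has mean zero on the edges with any given label, and on those with any given letter.

Let $W$ be null, of length at most $3\ell$. Then $\omega$ kills $(W[a]-W[a'])(1-g)$. Averaging over $g$ gives $\omega(W[a])=\omega(W[a'])$, and averaging over $a'$ then gives $\omega(W[a])=0$.

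For $\gamma\in\Gamma$ choose a word $W_\gamma$ of length $\ell$ and value $\gamma$. Let $F(a)$ be the mean of $\omega(W_\gamma[a])$ over $\gamma$. Suppose that $e,e'$ is a walk of length two from $a\in A$ to $a'$, with value $\gamma_0$. By the previous paragraph,
\[
\omega(e)-\omega(e')+\omega(W_\gamma[a'])=\omega(W_{\gamma\gamma_0}[a]).
\]
Averaging over $\gamma$ gives $\omega(e)-F(a)=\omega(e')-F(a')$. So $\omega(e)$ is the sum of a function of its end in $A$ and a function of its end in $C$.
\end{proof}

The \emph{cost} of $z\in L$ is the least value of $\|\lambda\|_1$ over chains with $\partial\lambda=z$. Let $A_0\subseteq A$ contain one vertex from each component of $\cG$.

\begin{lemma}\label{l:compress}
There are a set $V_0\subseteq X\cup B$ with $|V_0|\lesssim1$ and a linear map $r\colon\Z^V\to\Z^{V_0\cup A_0}$ such that, for each vertex $v$, the vector $v-r(v)$ lies in $L$ and has cost $\lesssim1$. The part of $r(v)$ in $A_0$ is $a_0$ for $v\in A$ and $-a_0$ for $v\in C$, where $a_0$ represents the component of $v$. It is zero for $v\in X\cup B$.
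\end{lemma}

\begin{proof}
There are $g_1,\dots,g_k\in G$, with $k=O(\ell)$, whose subproducts cover $G$. Indeed, if a set $S$ misses a proportion $\epsilon$ of $G$, then on average $S\cup Sg$ misses a proportion $\epsilon^2$. Let $B_0$ consist of the subproducts with at most three factors.

Write $b\in B$ as a subproduct $h_1\cdots h_m$, and expand $\prod_i(1+(h_i-1))$ in $\Z G$. The terms with at most three factors $h_i-1$ are supported on $B_0$, and we let $r(b)$ be their sum. Collect the other terms according to their last four factors. This gives $O(\ell^4)$ expressions
\[
y(h_{i_1}-1)(h_{i_2}-1)(h_{i_3}-1)(h_{i_4}-1),\qquad y\in G.
\]
Each has bounded cost, by Lemma~\ref{l:diff} applied to a word of length two.

Choose in the same way $O(\ell)$ elements whose subproducts cover $K$. Each is a product of $\ell$ squares, by Lemma~\ref{l:gap}. Let $X_0$ consist of $1$ and a root of each square used, and put $V_0=X_0\cup B_0$. Every $a\in A$ is joined to its representative $a_0$ by a walk of length $\lesssim1$ with labels in $X_0$. The boundary of this walk expresses $a-a_0$, modulo $L$, in terms of $X_0$ and $B$. Applying $r$ to the terms in $B$ defines $r(a)$. Finally, define $r$ on $c\in C$ and then on $x\in X$ by requiring that $r$ kills the boundaries of $e(1,c)$ and $e(x,1)$; on $X_0$ we instead keep $r(x)=x$.
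\end{proof}

\begin{prop}\label{p:short}
There is a set $E_0\subseteq E$ with $|E_0|\lesssim1$ such that, for every $z\in L$, some $\lambda\in\Z^{E_0}$ satisfies $r(\partial\lambda)=r(z)$ and $\|\lambda\|_1\lesssim\|z\|_1$. Consequently every $z\in L$ has cost $\lesssim\|z\|_1$.
\end{prop}

\begin{proof}
The vectors $r(\partial e)$ lie in $\Z^{V_0}$ and have norm $\lesssim1$. Let $E_0$ be a maximal set of edges for which they have distinct subset sums. Counting the possible sums gives $|E_0|\lesssim1$. By maximality there is a linear map $\psi\colon\Z^E\to\Z^{E_0}$, with matrix entries in $\{0,\pm1\}$, such that $r\partial\psi=r\partial$.

Let $0\ne z=\partial\lambda_0$ for a chain $\lambda_0$, and let $\lambda_1$ be the real solution from Lemma~\ref{l:real}. By Lemma~\ref{l:kernel} we can write $\psi(\lambda_0-\lambda_1)=\sum_ic_i\psi(\tau_i)$, where the $c_i$ are real and the $\tau_i$ are chains of norm at most $12\ell$ with boundary zero. At most $|E_0|$ terms are needed. Put
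\[
\lambda=\psi(\lambda_0)-\sum_i\lfloor c_i\rfloor\psi(\tau_i)
=\psi(\lambda_1)+\sum_i(c_i-\lfloor c_i\rfloor)\psi(\tau_i).
\]
The first expression shows that $\lambda$ is integral with $r(\partial\lambda)=r(z)$, and the second bounds its norm. Finally, $z'=z-\partial\lambda$ equals $z'-r(z')$, so it has cost $\lesssim\|z\|_1$ by Lemma~\ref{l:compress}.
\end{proof}

\section{Groups with few squares}\label{s:few}

When $K$ is small, the components of $\cG$ leave too little room for random choices. We use an algebraic construction instead.

\begin{prop}\label{p:few}
There is an absolute constant $c_0$ with the following property. Let $k\ge2$, and suppose that $|K|\le k$ and $|G:K|\ge|K|^2k^{c_0\log_2k}$. If $G$ is not obstructed at $3$, then it has a strong complete mapping.
\end{prop}

\begin{proof}
Fix $k$ and use induction on $|K|$. Note that a quotient of $G$ by a $2$-group is not obstructed at $3$.

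The centralizer $F=C_G(K)$ has index at most $|\mathrm{Aut}\,K|\le k^{\log_2k}$. The squares of its elements lie in its central subgroup $Z(K)$, so $F$ is nilpotent. Its Sylow $2$-subgroup $P$ is therefore normal in $G$, and $|G:P|\le k^{1+\log_2k}$. Put $Z=P\cap K$, a central subgroup of $P$.

\emph{Case 1: $Z\ne1$.} Let $\Omega=\{z\in Z:z^2=1\}$ have order $2^s$, and let $J$ be a maximal abelian subgroup of $P$. Conjugacy classes have size at most $k$, because $G'\le K$. Since $J=C_P(J)$, it follows that $|P|\le|J|k^{\log_2|J|}$. Thus $|J|\ge k^4$ if $c_0$ is large. Squaring is a homomorphism $J\to Z$, so its kernel contains a subgroup $N\ge\Omega$ of order $2^{3s}$.

For $u\in N$ and $g\in G$, the commutator $[u,g]$ lies in $Z$, and $1=(u^g)^2=[u,g]^2$. Hence $[N,G]\le\Omega$ and $N$ is normal. Passing to $G/N$ divides $|K|$ by $2^s$ and $|G:K|$ by $2^{2s}$. By induction, $G/N$ has a strong complete mapping.

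Suppose that it sends $x_0N$ to $Ny_0$, and let $\sigma(u)=x_0ux_0^{-1}$ on the $\mathbb F_2$-space $N$. For a linear map $M$ of $N$, send $x=x_0u$ to $y=M(u)y_0$. Then
\[
xy=x_0\,(M+1)(u)\,y_0,\qquad x^{-1}y=x_0^{-1}\,(M+\sigma)(u)\,y_0.
\]
So it suffices to find, for each coset, a map $M$ such that $M$, $M+1$ and $M+\sigma$ are invertible.

We have $\sigma^2=1$, since $K$ centralizes $N$, and $\sigma-1$ has rank at most $s$. By the Jordan form, we may reduce to a space of dimension $j\ge3$ on which $\sigma$ is the identity or a transvection. Let $M$ and $M'$ be the companion matrices of $t^j+t+1$ and $t^j+t^2+1$. Neither has $0$ or $1$ as an eigenvalue, so $M$ works for $\sigma=1$. As $M-M'$ has rank one, $\tau=MM'^{-1}$ is a transvection, and $M+\tau=M(1+M'^{-1})$ is invertible. All transvections are conjugate, so this case is complete.

\emph{Case 2: $Z=1$.} Now $P$ is central and embeds in the elementary abelian group $G/K$, so $G=G_0\times P$. Put $m=|G_0|$. By Theorem~\ref{t:lattice}, $d=d(G_0)$ is $1$ or $2$. By Proposition~\ref{p:short}, there is a chain $\lambda$ for $G_0$, of norm at most $(2m)^{O(1)}$, whose boundary is $d$ at every vertex.

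Write a power $h\ge2$ of $2$ as $mq+dt$ with $0\le t<m$. Add $t\lambda$ to $q$ times the sum of all edges. For some $h\le(2m)^{O(1)}$ the result is non-negative, and so is a multiset of edges covering every vertex $h$ times. If $c_0$ is large, we can write $P=Q\times Q\times R$ with $|Q|=h$ and $|R|\ge4$.

Give each edge $e=\{x,a,b,c\}$ of the multiset three elements $i_e,j_e,t_e\in Q$. We require the $i_e$ to be distinct at each vertex of $X$, the $j_e$ at each vertex of $B$, and the $t_e$ at each vertex of $A\cup C$. The last requirement can be met by K\H onig's edge-colouring theorem. On $G_0\times Q\times Q$, define
\[
(x,\,u,\,i_e)\longmapsto(b,\ u+t_e,\ u+t_e+j_e)\qquad(u\in Q).
\]
The product and the quotient are $(c,t_e,u+t_e+i_e+j_e)$ and $(a,t_e,u+t_e+i_e+j_e)$. Each of these four triples determines $e$ and $u$, so we have a strong complete mapping. The group $R$ also has one: regard it as a field and multiply by an element other than $0$ and $1$. The direct product of the two mappings is a strong complete mapping of $G$.
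\end{proof}

Put $\delta=\exp(-(\log n)^{1/5})$. Any fixed positive power of $\delta$ tends to zero faster than every power of $1/\ell$. Call $x\in G$ \emph{light} if $x^2$ has at most $\delta n$ square roots.

\begin{cor}\label{c:few}
Let $n$ be large. If $G$ is unobstructed and has fewer than $n/7$ light elements, then it has a strong complete mapping.
\end{cor}

\begin{proof}
The squares of the elements that are not light form a set $S$ of size at most $1/\delta$, closed under conjugation and inversion. Given $g\in G$, a random choice shows that there are $u,v$ for which none of $u,v,uv,gu,gv,guv$ is light.

In any group in which these six elements have trivial squares, each of $u$, $v$ and $uv$ inverts $g$, and so $g^2=1$. Hence, in the free group on $g,u,v$, the element $g^2$ is a product of conjugates of the six squares and their inverses. It follows that every square of $G$ is a product of boundedly many members of $S$. So $G$ has at most $\delta^{-O(1)}$ squares. This bounds $|K:G'|$. It also bounds the conjugacy class sizes by $\delta^{-O(1)}$, since a commutator is a product of three squares.

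Neumann and Vaughan-Lee \cite{NVL} proved that if all classes have size at most $b$, then $|G'|\le b^{(3+5\log_2b)/2}$. Thus $\log|K|=O((\log n)^{2/5})$, and Proposition~\ref{p:few} applies with $k=\max(|K|,2)$.
\end{proof}

\section{Absorbing a short relation}\label{s:gadget}

In Sections~\ref{s:gadget}--\ref{s:cover} we assume that $n$ is large and that $G$ has at least $n/7$ light elements. The aim of this section is to turn a short chain into a pair of matchings.

Let $\mu$ be the distribution of $x^2$ for a uniformly random light $x$, and let $\nu$ be its distribution for a uniformly random $x\in G$. Both are invariant under inversion and conjugation, so they commute under convolution. Moreover $\mu(g)\le7\delta$ for all $g$. For a measure $\kappa$ on $G$ and a multiset $R$ of vertices, write
\[
\kappa_R(g)=\sum_{v\in R}\kappa(gv^{-1}).
\]
A random set $Z\subseteq V$ is \emph{spread about $R$} if always $|Z|\lesssim1$, and
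\[
\Prob(v\in Z)\lesssim\frac1n+\sum_{i=1}^{O(\ell)}\sum_{j=0}^{O(\ell)}(\mu^{*i}*\nu^{*j})_R(v)\qquad(v\in V).
\]
An event holds \emph{almost always} if it fails with probability $\lesssim\delta$. We use three immediate properties of a set $Z$ spread about $R$.
\begin{itemize}\itemsep0pt
\item If $|R|\lesssim1$, then $Z$ almost always misses any given set of size $\lesssim1$.
\item The set $Z$ remains spread after conditioning on an event that holds almost always.
\item If, conditionally on $Z$, the set $Z'$ is spread about $R\cup Z$, then $Z'$ is spread about $R$.
\end{itemize}
The last property will be iterated only a bounded number of times.

\subsection{Paths and cycles}

\begin{lemma}\label{l:path}
Let $u,v\in A\cup C$ be joined by a walk whose word has value $\gamma$. There is a random walk $\pi$ from $u$ to $v$, of length $O(\ell)$ and with value $\gamma$, which has the following properties.
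\begin{enumerate}\itemsep0pt
\item[(a)] Its inner vertices form a set spread about $\{u,v\}$, and a given element is a label or a letter of $\pi$ with probability $\lesssim1/n$. Almost always no inner vertex, label or letter is repeated.
\item[(b)] Suppose that the word of $\pi$, or its reverse, is completed by fixed letters to a null word $W$. Let $a\in A$ be uniformly random. Two given steps of $W[a]$, at least one of which takes its letter from $\pi$, have the same label with probability at most $21/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $k\in\{8\ell,8\ell+1\}$ of the right parity, and walk $k$ steps from $u$ with independent labels. If $i$ is even and $i<k$, the $i$th label is uniform in $G$, and we call the step \emph{free}. The other labels are uniform among the light elements. Let $\pi$ be this walk conditioned to have value $\gamma$.

Before conditioning, the values of the initial segments form a Markov chain alternating between $\Gamma$ and $s_1\Gamma$. A step with a fixed label is a bijection between these sets, since a second step with that label undoes it. So every transition matrix is doubly stochastic. A free step has a uniformly random letter. By Lemma~\ref{l:gap}, all transition probabilities across a stretch containing $\ell$ free steps therefore lie between $1/(2|\Gamma|)$ and $3/(2|\Gamma|)$.

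Given any two steps, there is such a stretch that contains neither. The distribution of the steps of $\pi$ outside the stretch is then at most three times that of two independent unconditioned walks, one starting at $u$ and the other at $v$. It suffices to bound the relevant probabilities for these two walks.

In each of them the first step is light and no two consecutive steps are free. Each step multiplies the position on the left by an independent element with distribution $\mu$ or $\nu$. Given the earlier steps, the next label or letter takes any value with probability at most $7/n$. These facts give (a).

For (b), read $W$ cyclically. The two steps are joined by an arc that avoids the stretch. We can reveal the two walks so that the last letter of this arc to be revealed is at one of its ends. As $W$ is null, we may start $W[a]$ from a uniformly random vertex at the other end. Only one value of the last letter then makes the two labels equal.
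\end{proof}

The closed walk $W[a]$ may well repeat vertices, because its labels need not be light. The next lemma pulls its loops apart without changing their letters. A \emph{cycle} is a closed walk with no repeated vertex, possibly of length two.

\begin{lemma}\label{l:loops}
Let $W=(b_1,\dots,b_k)$ be null. There are random edges $f_1,\dots,f_k$, partitioned into cycles of $\cG$, with the following properties.
\begin{enumerate}\itemsep0pt
\item[(a)] The edge $f_i$ has sign $(-1)^{i-1}$ and is uniform among the edges with letter $b_i$.
\item[(b)] The probability that $f_i$ and $f_j$ lie on one cycle and share a label is at most the probability that the $i$th and $j$th steps of $W[a]$ share a label, for uniformly random $a$.
\item[(c)] With probability at least $1-2k^4/n$, no two cycles share a label or a vertex of $A\cup C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Follow $W[a]$ and erase each cycle as soon as it closes. For each erased cycle, record the interval of positions from its first edge to its last. These intervals form a family $\mathcal I(a)$ in which any two are nested or disjoint. The cycle of an interval consists of those of its positions that lie in no smaller interval. Put $\Omega_J=\{a:J\in\mathcal I(a)\}$.

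Choose independently a uniform $a_*\in A$, and a uniform $a_J\in\Omega_J$ whenever this set is non-empty. First \emph{visit} the maximal intervals of $\mathcal I(a_*)$. On visiting $J$, keep the cycle of $J$ in $W[a_J]$, and visit the maximal members of $\mathcal I(a_J)$ properly contained in $J$. The cycles kept supply exactly one edge $f_i$ for each position $i$.

We claim that $J$ is visited with probability $|\Omega_J|/n$. This follows by downward induction on $J$, splitting $\Omega_J$ according to the parent of $J$ in $\mathcal I(a)$, if it has one. So for each $a\in\Omega_J$, the probability that $J$ is visited and $a_J=a$ is $1/n$. This proves (a) and (b).

Whether $J$ is visited is independent of $a_J$, as are the cycles kept for intervals not contained in $J$. Those cycles involve at most $2k$ labels and vertices of $A\cup C$. The label and the ends of a given step of $W[a]$ are bijective functions of $a$. Hence the probability that $J$ is visited and its cycle meets one of the others is at most
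\[
\frac{|\Omega_J|}{n}\cdot\frac{2k^2}{|\Omega_J|}.
\]
Summing over the at most $k^2$ intervals proves (c).
\end{proof}

\subsection{Removing repeated vertices}

A \emph{signed list} is a list of edges with signs, in which nothing is cancelled. Each edge gives an \emph{occurrence}, with its sign, of each of its vertices. A list \emph{realizes} a collection of signed vertices, called \emph{terminals}, if its occurrences are the terminals together with one positive and one negative occurrence of each vertex in some other set, called its \emph{interior}. It \emph{partly realizes} them if its labels are distinct and this condition holds when the part $X$ is ignored.

\begin{lemma}\label{l:realize}
Let $\lambda$ be an edge $e$, or a difference $e-e'$ where $e\cap e'=\{v\}$ and $v\notin X$. Let $R$ be the set of vertices of these edges in $A\cup C$.
\begin{enumerate}\itemsep0pt
\item[(a)] The part of $\partial\lambda$ outside $X$ is partly realized by a random list $\sigma$ whose interior is spread about $R$. Any given label occurs in $\sigma$ with probability $\lesssim1/n$.
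\item[(b)] The vector $\partial\lambda$ is realized by a random list whose interior is spread about $R$. If $\lambda=e$, the four terminals lie on four different edges, and the edge through the terminal in $X$ has any given letter with probability $\lesssim1/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $e=\{x,a,b,c\}$ and $e'=\{x',a',b',c'\}$. For a null word $W$, let $W^\circ$ be the signed list from Lemma~\ref{l:loops}. All paths below are chosen independently by Lemma~\ref{l:path}, and we use the same symbol for a path and its word.
\begin{itemize}\itemsep0pt
\item If $\lambda=e$, take $\pi$ from $a$ to $c$ with value $s_b$. Put $W=(\pi,b)$ and $\sigma=\pi-W^\circ$.
\item If $v\in B$, take $\pi$ from $a$ to $c$ and $\pi'$ from $a'$ to $c'$, both with value $s_b$. Put $W=(\pi,\overline{\pi'})$ and $\sigma=\pi-\pi'-W^\circ$.
\item If $v\in C$, take $\pi$ from $a$ to $a'$ with value $s_{b'}s_b$. Put $W=(\pi,b',b)$ and $\sigma=\pi-W^\circ$. The case $v\in A$ is the same with $A$ and $C$ interchanged.
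\end{itemize}
In every case $W$ is null and the terminals occur with the required signs. Each letter of a path occurs once more, with the opposite sign, in $-W^\circ$.

We check that almost always there are no further coincidences. For the paths this follows from Lemma~\ref{l:path}(a). Given the paths, each label or end of an edge of $W^\circ$ is uniform, so it almost always avoids the paths and the terminals. Within $W^\circ$ we apply Lemmas~\ref{l:loops} and~\ref{l:path}(b). The only pair of positions not covered is the pair $b',b$ in the third case, and two different edges with a common end have different labels. Conditioning on the absence of coincidences proves (a).

For (b), choose $h\in G$ uniformly and form the list $\sigma-\sigma h+\lambda h$. Each label of $\sigma$ occurs once with each sign, and so does each translated vertex. The translated vertices are uniform, so they almost always avoid the others. The labels of $\sigma$ almost always avoid those of $\lambda$. We condition on these events. If $\lambda=e$, then $a$ and $c$ lie on the first and last edges of $\pi$, while $b$ lies on an edge of $W^\circ$ and $x$ lies on $eh$.
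\end{proof}

\begin{prop}\label{p:gadget}
Let $S\subseteq V$ satisfy $\one_S\in L$ and $|S|\lesssim1$. There is a random set $Z\subseteq V\setminus S$, spread about $S$, such that both $Z$ and $Z\cup S$ have perfect matchings.
\end{prop}

\begin{proof}
\emph{Step 1: spreading a chain.} By Proposition~\ref{p:short}, $\one_S$ is the boundary of a chain of norm $\lesssim1$. As $\one_S$ is balanced, we can pair $S\cap A$ with $S\cap C$ within the components of $\cG$. Join each pair by a path from Lemma~\ref{l:path}. The chain is the sum of these paths and of closed walks of total length $\lesssim1$.

Let $T$ be one of the closed walks, started in $A$, and let $W$ be its word. Choose $g,h,g'$ and $a$ independently and uniformly, take $W'$ from Lemma~\ref{l:diff}, and replace $T$ by
\[
\bigl(T-T(1-g)(1-h)(1-g')\bigr)+W'[a](1-g').
\]
The boundary is unchanged. The first bracket is a signed sum of seven translates of $T$, each by a uniformly distributed element. So every vertex of $A\cup C$ in the replacement is uniformly distributed. We obtain a signed list with boundary $\one_S$ whose vertices in $(A\cup C)\setminus S$ are spread about $S$.

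\emph{Step 2: splitting.} Call the occurrences in this list \emph{old}. Set aside one positive occurrence of each vertex of $S$. Arrange the other old occurrences in pairs, each consisting of a positive and a negative occurrence of one vertex. Now replace every edge by an independent realization from Lemma~\ref{l:realize}(b), with the appropriate sign. Almost always the interiors are disjoint and avoid the old vertices. Every old occurrence then lies on its own edge, whose other three vertices are interior.

\emph{Step 3: elimination.} Consider a pair of old occurrences of $v$, lying on a positive edge $e$ and a negative edge $e'$. These come from different realizations, so $e\cap e'=\{v\}$. If $v\notin X$, replace $e-e'$ by the realization in Lemma~\ref{l:realize}(b).

If $v\in X$, write $e=e(v,y)$ and $e'=e(v,y')$. Take $\sigma$ from Lemma~\ref{l:realize}(a) for the edge $e(v,1)$, and replace $e-e'$ by $\sigma y-\sigma y'$. Given Step~1, the letters $y,y'$ are independent and take any value with probability $\lesssim1/n$. So almost always $\sigma y$ and $\sigma y'$ share only their labels, and then this list realizes $\partial(e-e')$.

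Make these replacements independently. Their interiors are spread about the vertices of $A\cup C$ already chosen. Almost always they avoid each other and all earlier vertices. Condition on the success of all three steps. The final list realizes $\one_S$, and its interior $Z$ is spread about $S$. Its negative edges form a perfect matching of $Z$, and its positive edges form one of $Z\cup S$.
\end{proof}

\section{The absorber}\label{s:absorber}

A multiset $R$ of vertices is \emph{$\eta$-sparse} if $\mu_R(g)\le\eta$ for every $g\in G$. Averaging over $g$ shows that then $|R|\le\eta n$. Let $\kappa$ be the average of the measures $\mu^{*i}*\nu^{*j}$ with $1\le i\le\ell^2$ and $0\le j\le\ell^2$. It is symmetric and is the convolution of $\mu$ with a probability measure, so $\kappa_R\le\eta$ for every $\eta$-sparse $R$. A set spread about $R$ contains a given vertex $v$ with probability $\lesssim1/n+\kappa_R(v)$.

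\begin{lemma}\label{l:embed}
Let $t\ge1$ and $\delta^{1/2}\le\eta\le1/(500t^3)$. Let $Z_1,\dots,Z_N$ be random sets, where $N\le\eta n$, such that
\[
|Z_i|\le t,\qquad\Prob(v\in Z_i)\le t\bigl(1/n+\kappa_{R_i}(v)\bigr),\qquad|R_i|\le t.
\]
Suppose that the multiset union of the $R_i$ is $\eta$-sparse, and let $D$ be an $\eta$-sparse set. Then the $Z_i$ have outcomes which are pairwise disjoint, avoid $D$, and have $100t\eta$-sparse union.
\end{lemma}

\begin{proof}
Choose the sets in turn, conditioning each to avoid $D$ and its predecessors. Stop if their union ceases to be $100t\eta$-sparse. Until then the forbidden set is $101t\eta$-sparse, so the unconditioned $Z_i$ meets it with probability at most $t(1+t)\cdot101t\eta\le1/2$. Conditioning therefore at most doubles probabilities.

For fixed $g$, the increments $\mu_{Z_i}(g)$ are at most $7t\delta$, and their conditional expectations have sum at most $16t\eta$. By the Chernoff bound for adapted sequences, their sum exceeds $100t\eta$ with probability at most $e^{-\eta/\delta}<n^{-2}$. So with positive probability we never stop.
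\end{proof}

For $v\in V$, let $\theta_v$ be the following distribution on the edges through $v$. It is uniform if $v\in X$, and otherwise it is uniform on those with a light label. Thus $\theta_v(e)\le7/n$, and
\begin{equation}\label{e:star}
\theta_v\{e:u\in e\}\le7/n+\mu(uv^{-1})\qquad(u\ne v).
\end{equation}
The second term is not needed if $v\in X\cup B$. Put $\epsilon=1/2000$ and $p=\delta^{\epsilon/10}$.

\begin{lemma}\label{l:reserve}
There is a $5p$-sparse set $U$, meeting every component of $\cG$, such that $\one_U$ is balanced and $\theta_v\{e:e\setminus\{v\}\subseteq U\}\ge p^3/8$ for all $v\in V$.
\end{lemma}

\begin{proof}
Since $\mu$ is supported on $K$, we have $|K|\ge1/(7\delta)$. Choose $\lceil p|K|\rceil$ random vertices from each coset of $K$ in each part. Then $\one_U$ is balanced, and sparseness follows from the Chernoff bound for sampling without replacement.

Given $v$, reveal the other three parts in turn, beginning with $C$ if $v\in A$ and with $A$ if $v\in C$. At each stage the surviving $\theta_v$-mass is a weighted count of the chosen vertices. The weights are at most $7\delta$ at the first stage and at most $7/n$ afterwards. With probability at least $1-n^{-2}$, each stage therefore retains a proportion at least $p/2$ of the mass.
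\end{proof}

Fix such a set $U$.

\begin{prop}\label{p:absorber}
There is a set $Y\subseteq V\setminus U$ such that $U\cup Y$ is $\sqrt p$-sparse, and $Y\cup S$ has a perfect matching for every $S\subseteq U$ with $\one_S\in L$.
\end{prop}

\begin{proof}
We first build an abstract system of \emph{nodes}, each with a value in $\Z^V$, and \emph{links}, which are sets of nodes whose values have sum in $L$.

Take as \emph{generators} the vectors $r(u)-u$ for $u\in U$, together with $N$ copies of each vector $\pm r(\partial e)$ for $e\in E_0$. By Proposition~\ref{p:short}, we can choose $N\lesssim|U|$ so that, for every $S$ in the statement,
\[
-\one_S=\sum_{u\in S}(r(u)-u)-r(\one_S)
\]
is the sum of a subfamily of the generators. Write each generator as a sum of $\lesssim1$ terms $\pm v$. Make a node for each term, with that value, and let the nodes of each generator form a link. Each $u\in U$ is also a node, with value $u$.

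Suppose that there are now $k>0$ nodes of value $\pm v$. Take a Bene\v s network \cite{Benes} with at least $k$ inputs and outputs. This is a digraph of bounded degree, with $O(k\ell)$ vertices, in which any set of inputs can be joined to any equally large set of outputs by vertex-disjoint paths. Give each of its vertices an entry node of value $-v$ and an exit node of value $v$, and let these two form a link. For each arc, link the exit of its tail to the entry of its head. Link the original nodes of value $v$ to the entries of distinct inputs, and those of value $-v$ to the exits of distinct outputs. Do this for every $v$. There are $\lesssim pn$ nodes in all, and each lies in $O(1)$ links.

For each $S$ in the statement, the nodes outside $U\setminus S$ can be partitioned into links. To see this, choose generators with sum $-\one_S$, and use the links of all the other generators. Among the nodes of the chosen generators and of $S$, the values $v$ and $-v$ occur equally often. Join them by disjoint paths through the network for $v$, and use the links along the arcs and at the two ends of these paths. At each unused vertex of the network, use the link between its entry and exit.

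A representative $a_0\in A_0$ may be the value of many nodes, so we redistribute these values. For each $u\in U\cap(A\cup C)$ in its component, Lemma~\ref{l:compress} shows that $a_0$ is congruent modulo $L$ to $\pm u$ plus a vector of norm $\lesssim1$ supported on $X\cup B$. The number of nodes of value $\pm a_0$ is $O(\ell)$ times the number of such $u$. Replace their values by these congruent vectors, using each $u$ only $O(\ell)$ times and leaving the nodes in $U$ alone. The vertices of $A\cup C$ that appear in values now form an $O(\ell p)$-sparse multiset.

Next we replace nodes by sets of vertices. If $e$ is chosen according to $\theta_v$, then the indicator of $e\setminus\{v\}$ is congruent to $-v$. Applying the same operation to each of these three vertices gives nine vertices with sum congruent to $v$. Take unions of independent sets of these two kinds, conditioned on there being no repetitions. In this way every value is congruent to the indicator of a random set that is spread about the vertices of $A\cup C$ in its support. By Lemma~\ref{l:embed}, we can choose such sets for all the nodes outside $U$, disjoint from one another and from $U$. Their union is $\eta$-sparse for some $\eta\lesssim p$.

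Each link has now become a set of size $\lesssim1$ with indicator in $L$. Apply Proposition~\ref{p:gadget} to every link, and use Lemma~\ref{l:embed} again to make the resulting sets $Z$ disjoint from one another and from the earlier sets. Let $Y$ be the union of all the sets chosen. Then $U\cup Y$ is $\eta'$-sparse for some $\eta'\lesssim p$, and hence is $\sqrt p$-sparse. Given $S$, match each link of the partition together with its set $Z$, and match every other set $Z$ on its own.
\end{proof}

\section{Covering the remaining vertices}\label{s:cover}

Put $D=U\cup Y$ and $\eta=\sqrt p$. Since $Y$ has a perfect matching, $\one_D$ is balanced. We first correct the degrees of $\cH-D$ by weighting its edges.

\begin{lemma}\label{l:boost}
There are weights $w(e)\in[1/(2n),30/n]$ on the edges avoiding $D$ such that $\partial w=\one_{V\setminus D}$.
\end{lemma}

\begin{proof}
For $z\in\R^V$ put $\|z\|_\mu=\max_g\sum_v|z(v)|\mu(gv^{-1})$. Then $\|z\|_1/n\le\|z\|_\mu\le4\|z\|_\infty$. For $v\notin D$, let $\phi(v)$ be the proportion of the edges through $v$ that meet $D$, and let $\phi=0$ on $D$. We have $\phi(v)\le\eta+\nu_D(v)$, so $\|\phi\|_\mu\le8\eta$. By \eqref{e:star}, the edges meeting $D$ have $\theta_v$-measure at most $8\eta$.

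Let $z$ be balanced and zero on $D$. Put $\lambda_1=\sum_vz(v)\theta_v$. By \eqref{e:star}, $\|z-\partial\lambda_1\|_\infty\le8\|z\|_\mu$. Lemma~\ref{l:real} gives $\lambda_2$ with $\partial(\lambda_1+\lambda_2)=z$ and $\|\lambda_2\|_\infty\lesssim\|z\|_\mu/n$. Let $\Phi(z)$ be the restriction of $\lambda_1+\lambda_2$ to the edges avoiding $D$.

The error $z'=z-\partial\Phi(z)$ is again balanced and zero on $D$. For $v\notin D$, the number $z'(v)$ is the total weight of the discarded edges through $v$. Separating the contribution of $z(v)\theta_v$ gives the first of the following bounds, and $\|\lambda_1+\lambda_2\|_\infty\lesssim\|z\|_\infty/n$ gives the second:
\[
|z'(v)|\lesssim\eta|z(v)|+\|z\|_\mu,\qquad|z'(v)|\lesssim\|z\|_\infty\,\phi(v).
\]
So the norm $\|z\|_*=\|z\|_\infty+\eta^{-1/2}\|z\|_\mu$ satisfies $\|z'\|_*\lesssim\eta^{1/2}\|z\|_*$.

Start with weight $1/n$ on every edge avoiding $D$. The deficit is $z_0=\phi$, which is balanced and has $\|z_0\|_*\le2$. Put $z_{i+1}=z_i'$ and add $\sum_i\Phi(z_i)$ to the weights. The series converges and gives the right boundary. The term $\lambda_1$ for $z_0$ takes values in $[0,28/n]$, and all the other terms together are $o(1/n)$.
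\end{proof}

We use the following case of \cite[Theorem~1.2]{EGJ}.

\begin{quotedtheorem}[Ehard, Glock and Joos]
Let $\epsilon_0=1/1600$ and let $\Delta$ be sufficiently large. Consider a $4$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1/2}$, and at most $\exp(\Delta^{\epsilon_0^2})$ edges. Take at most $\exp(\Delta^{\epsilon_0^2})$ non-negative weight functions on its edges, each with total at least $\Delta^{3/2}$ times its maximum. Then there is a matching that carries a proportion $(1\pm\Delta^{-\epsilon_0})/\Delta$ of the total of each function.
\end{quotedtheorem}

\begin{prop}\label{p:nibble}
There is a matching in $\cH-D$ whose uncovered vertices form a $\delta^\epsilon$-sparse set.
\end{prop}

\begin{proof}
For $a\in A\setminus D$ and $c\in C\setminus D$, let $w(ac)$ be the total weight of the edges through both. Call the pair, and these edges, \emph{thick} if $w(ac)>30\delta$, and \emph{thin} otherwise. Edges with light labels are thin, so the thin edges at each vertex of $(A\cup C)\setminus D$ have total weight at least $1/15$. We shall decide in advance which thick pairs are to be used.

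\emph{A random matching of thick pairs.} The weights $w(ac)$ form an interior point of the matching polytope of the bipartite graph of thick pairs. Let $M$ be the random matching of maximum entropy subject to $\Prob(ac\in M)=w(ac)$. By Lagrange multipliers, the probability of $M$ is proportional to $\prod_{ac\in M}\beta(ac)$ for some positive numbers $\beta(ac)$. Let $\xi_v$ be the indicator that $M$ does not cover $v$. Then $\Ex\xi_v$ is the thin weight at $v$.

Let $M'$ be an independent copy of $M$. Given their multiset union, the pair $(M,M')$ is obtained by interchanging the two matchings independently, with probability $1/2$, on each component. An interchange alters $\xi$ only at the ends of a path. Now
\[
2\,\mathrm{Cov}(\xi_a,\xi_c)=\Ex(\xi_a-\xi_a')(\xi_c-\xi_c'),
\]
and the conditional expectation on the right vanishes unless $a$ and $c$ are the ends of one path. Such a path has odd length, so the product is then $1$. Hence
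\[
q(ac):=\Ex\xi_a\xi_c\ge\Ex\xi_a\,\Ex\xi_c\ge1/225.
\]

For a thick pair we have $w(ac)=\beta(ac)q(ac)$, so the numbers $\beta$ have sum at most $225$ at each vertex. Given that certain pairs lie in $M$, any vertex outside them is therefore uncovered with probability at least $1/226$. Exploring $M$ and $M'$ alternately, we find that with probability at least $1-n^{-10}$ all components of their union have $O(\ell)$ vertices.

This gives a concentration principle. Let $f$ be a function of a matching. Suppose that, when the components have this size, an interchange on the $i$th component changes $f$ by at most $c_i$, where $\sum c_i^2=O(\delta)$. Given the union, $f(M)-f(M')$ has mean zero. By McDiarmid's inequality, it exceeds $\delta^{1/3}$ in modulus with probability at most $n^{-9}$ overall. As $M'$ is independent of $M$, it follows that $f(M)$ is within $\delta^{1/3}$ of a constant, with probability at least $1-n^{-9}$.

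\emph{New weights.} For an edge $e$ of $\cH-D$ with ends $a,c$, put
\[
w'(e)=\begin{cases}
w(e)/w(ac)&\text{if $e$ is thick and $ac\in M$,}\\
0&\text{if $e$ is thick and $ac\notin M$,}\\
w(e)\xi_a\xi_c/q(ac)&\text{if $e$ is thin.}
\end{cases}
\]
Then $\Ex w'(e)=w(e)$ and $w'(e)\le1/(\delta n)$.

Let $v\in(X\cup B)\setminus D$. The edges through $v$ are disjoint in $A\cup C$, so an interchange on $j$ vertices changes $\partial w'(v)$ by at most $j/(\delta n)$. The principle applies to $\partial w'(v)$, whose mean is $1$.

Let $a\in A\setminus D$. If $M$ covers $a$, then $\partial w'(a)=1$. Otherwise $\partial w'(a)$ equals
\[
f_a=\sum_{c:\ ac\text{ thin}}w(ac)\xi_c/q(ac).
\]
The coefficients are $O(\delta)$ and have bounded sum, so the principle applies to $f_a$. Since $\Ex\xi_af_a=\Ex\xi_a\ge1/15$, the constant is $1+O(\delta^{1/3})$. The same holds in $C$. We may thus fix $M$ such that $\partial w'=1+O(\delta^{1/3})$ throughout $V\setminus D$.

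\emph{The matching.} Select each edge independently with probability $w'(e)/\delta$. By the Chernoff bound, we may assume that all degrees outside $D$ are $(1+O(\delta^{1/3}))/\delta$, and that all pairs not in $M$ have codegree $O(\ell)$. In each selected thick edge, replace the vertex in $C$ by a new vertex of degree one. This removes the large codegrees. It does not change which sets of edges are matchings, because the two vertices of a pair in $M$ lay on the same selected edges.

Apply the quoted theorem, taking $\Delta$ to be the maximum degree. For $g\in G$ use the weight function $e\mapsto\mu_e(g)$, computed from the original vertices of $e$. Its maximum is at most $28\delta$. Its total is $(1+O(\delta^{1/3}))\Delta\,\mu_{V\setminus D}(g)$, where $3\le\mu_{V\setminus D}(g)\le4$. The hypotheses hold, since $\Delta^{\epsilon_0^2}$ grows faster than $\log n$. The set $R$ of uncovered vertices then satisfies $\mu_R(g)=O(\delta^{\epsilon_0})\le\delta^\epsilon$ for every $g$.
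\end{proof}

\section{The classification}\label{s:main}

\begin{theorem}\label{t:main}
There is an absolute constant $n_0$ such that a finite group of order at least $n_0$ has a strong complete mapping if and only if it has neither a non-trivial cyclic Sylow $2$-subgroup nor a non-trivial cyclic Sylow $3$-subgroup with a normal complement.
\end{theorem}

\begin{proof}
By Theorem~\ref{t:lattice}, the condition is equivalent to $\one_V\in L$, and so it is necessary. Assume that it holds. By Corollary~\ref{c:few}, we may suppose that $G$ has at least $n/7$ light elements. Take $U$ and $Y$ from Section~\ref{s:absorber}. Take the matching of Proposition~\ref{p:nibble}, and let $R$ be the set of vertices outside $U\cup Y$ that it misses.

For $v\in R$, choose an edge $e$ according to $\theta_v$, conditioned on $Z_v=e\setminus\{v\}$ lying in $U$. By Lemma~\ref{l:reserve} and \eqref{e:star}, these sets satisfy the hypotheses of Lemma~\ref{l:embed} with $R_v=\{v\}$, $t\lesssim p^{-3}$, $\eta=\delta^\epsilon=p^{10}$, and no forbidden vertices. We can therefore choose them to be disjoint.

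We now have a matching that covers everything except $Y\cup S$, for some $S\subseteq U$. The vectors $\one_V$ and $\one_Y$ and the boundary of this matching all lie in $L$. Hence $\one_S\in L$, and Proposition~\ref{p:absorber} completes the perfect matching of $\cH$.
\end{proof}

A perfect group has no non-trivial cyclic quotient, so we obtain the following.

\begin{cor}
All but finitely many finite perfect groups have a strong complete mapping. In particular, this holds for all but finitely many non-abelian finite simple groups.
\end{cor}

\begin{cor}\label{c:semigroups}
Let $S$ be a finite semigroup whose non-trivial maximal subgroups have order at least $n_0$.
\begin{enumerate}\itemsep0pt
\item[(a)] If the maximal subgroups of $S$ are unobstructed, then $S$ has a strong complete mapping if and only if it is a union of groups.
\item[(b)] If $S$ is inverse, then it has a strong complete mapping if and only if it is the union of its maximal subgroups and all of these are unobstructed.
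\end{enumerate}
\end{cor}

\begin{proof}
A finite semigroup with a strong complete mapping is a union of groups \cite[Theorem~13.1]{ABCHK}. Conversely, a union of groups is the disjoint union of its maximal subgroups, and strong complete mappings of these combine to give one of $S$. With Theorem~\ref{t:main}, this proves (a) and the sufficiency in (b).

Complete mappings and orthomorphisms preserve every ideal \cite[Proposition~3.1]{ABCHK}, and hence every $\mathcal J$-class. In an inverse semigroup that is a union of groups, the $\mathcal J$-classes are the maximal subgroups. So a strong complete mapping restricts to one on each maximal subgroup, which must then be unobstructed.
\end{proof}

\section{Problems}\label{s:problems}

Theorem~\ref{t:main} leaves finitely many groups undecided. By Theorem~\ref{t:lattice}, no further divisibility condition can exclude any of them.

\begin{problem}
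Are the two non-abelian groups of order $8$ the only unobstructed finite groups without a strong complete mapping?
\end{problem}

The proof of Proposition~\ref{p:nibble} suggests that the distribution of squares affects the number of solutions, even though it does not affect their existence.

\begin{problem}
Determine the number of strong complete mappings of an unobstructed group of order $n$ up to a factor $e^{o(n)}$.
\end{problem}

In a semigroup that is not inverse, a strong complete mapping may move elements between maximal subgroups.

\begin{problem}
Which Rees matrix semigroups over obstructed groups have a strong complete mapping?
\end{problem}

\end{document}
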